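\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\HH{\mathcal H}
\newcommand\M{\mathcal M}
\newcommand\ff{\mathfrak f}
\newcommand\bb{\mathfrak b}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Rad{Rad}
\DeclareMathOperator\Prob{Prob}
\DeclareMathOperator\Prim{Prim}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\rk{rk}

\begin{document}

\title{Ideal separation for reduced C$^*$-algebras of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

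\begin{abstract}
Given a linear group $\Gamma$ over an arbitrary field, we show that every ideal of $C^*_r(\Gamma)$, and more generally of every reduced crossed product $C_0(X)\rtimes_r\Gamma$, is the closure of its intersection with the $\ell^1$-algebra. This answers, in a stronger form, a question of Austad and Raum. When $\Gamma$ is finitely generated, we prove that every primitive ideal of $C^*_r(\Gamma)$ is induced from a maximal ideal of the C$^*$-algebra of an amenable subgroup, and we describe the Jacobson topology in these terms. We also show that ideal separation fails for $\Z\wr G$ whenever $G$ is finitely generated and not exact, which gives a negative answer to a question of Austad and Thiel.
\end{abstract}

\maketitle

\section*{Introduction}

The reduced C$^*$-algebra of a discrete group $\Gamma$ is a completion of $\ell^1(\Gamma)$, and a priori its ideals need not contain any nonzero summable functions. One says that $\Gamma$ has the \emph{ideal separation property} if every ideal of $C^*_r(\Gamma)$ is the closure of its intersection with $\ell^1(\Gamma)$. This means that weak containment of tempered representations, which is defined by norm inequalities, can be read off from their kernels in $\ell^1(\Gamma)$. Our aim is to establish this property for all linear groups and to show that it fails for some other groups.

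For amenable groups the property is known as $*$-regularity. Boidol, Leptin, Sch\"urman and Vahle~\cite{BLSV} proved it for groups of polynomial growth. Boidol proved it for semidirect products of abelian groups~\cite{Bo2}, and showed that it fails for some connected solvable Lie groups~\cite{Bo1}.

For nonamenable groups the main source of examples has been C$^*$-simplicity. In particular, a linear group with trivial amenable radical has no nontrivial ideals to separate~\cite{BKKO}. Once the radical is nontrivial, the ideals depend on its representations and on their stabilizers, which have amenable radicals of their own. Austad and Raum~\cite{AR} studied in this situation the weaker \emph{ideal intersection property}, which requires only that every nonzero ideal contain a nonzero summable element. They proved it for all actions of several classes of groups, including virtually polycyclic groups, lattices in connected Lie groups and linear groups over the integers of a number field, and they asked whether it holds for all linear groups. Austad and Thiel~\cite{AT} then obtained permanence results for ideal separation, which cover groups such as $\Z\times\mathbb F_2$, and asked whether every discrete group has this property~\cite[Question~E]{AT}. We also mention the recent work of Hume~\cite{Hu}, which gives an algebraic criterion for the kernel of a quasi-regular representation of an amenable group to be nonzero.

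Our starting point is a result on a different problem. Christensen and Neshveyev~\cite{CN1} determined the Jacobson topology for amenable \'etale groupoids with abelian isotropy; see~\cite{CN2} for an extension. Their argument fixes finitely many bisections and splits a vector according to which of them meet the isotropy. Since there are only finitely many pieces, a spectral gap on each piece yields a gap for the whole vector. We show that this splitting can be carried out, with uniform bounds, for isometric representations on Banach spaces. It can then be applied to quotients of $\ell^1$-algebras, where it produces summable elements of ideals.

\smallskip

In this paper we prove ideal separation for all actions of linear groups (Corollary~\ref{cor:linear}). More generally, we prove it for exact groups in which every subgroup has a virtually solvable normal subgroup with C$^*$-simple quotient (Theorem~\ref{thm:main}). The passage to amenable subgroups is provided by an analogue, for $C^*_r(\Gamma)$, of the Effros--Hahn theorem of Sauvageot~\cite{Sa} and Gootman--Rosenberg~\cite{GR}, together with a form of Frobenius reciprocity (Theorem~\ref{thm:EH}). In the opposite direction, we show that for a finitely generated group $G$, ideal separation for $\Z\wr G$ forces $G$ to be exact (Theorem~\ref{thm:nonexact}). Hence the question of Austad and Thiel has a negative answer. We do not decide whether all amenable discrete groups are $*$-regular.

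\smallskip

Section~\ref{sec:prelim} contains notation and background. In Section~\ref{sec:prim} we describe the primitive ideals. In Section~\ref{sec:gap} we adapt the argument of~\cite{CN1} to Banach modules. In Section~\ref{sec:ISP} we combine the two results and construct the counterexamples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Induced ideals}
All groups are discrete, and ideals of C$^*$-algebras are closed and two-sided. A unitary representation of $\Gamma$ is \emph{tempered} if it extends to $C^*_r(\Gamma)$. We write $\prec$ for weak containment and $\Rad\Gamma$ for the largest amenable normal subgroup of $\Gamma$.

If $H\subset\Gamma$ is an amenable subgroup, we have a conditional expectation $E_H\colon C^*_r(\Gamma)\to C^*(H)$. For a representation $\sigma$ of $H$ with kernel $P\subset C^*(H)$, the representation $\Ind^\Gamma_H\sigma$ is tempered and has kernel
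\begin{equation}\label{eq:ind}
\Ind P=\{x\in C^*_r(\Gamma): E_H(s^{-1}xt)\in P\ \text{for all}\ s,t\in\Gamma\}.
\end{equation}
In particular, $\Ind P\cap C^*(H)\subset P$.

The next lemma is known, cf.~\cite{Ec}. We include a short proof.

\begin{lemma}\label{lem:simple}
Let $H$ be a normal subgroup of $K$ such that $K/H$ is abelian or finite. If $\sigma$ is a factor representation of $K$ and $B:=\sigma(C^*(H))$ is simple, then $\sigma(C^*(K))$ is simple.
\end{lemma}

\begin{proof}
Suppose $K/H$ is abelian. Choose $\theta\prec\sigma$ whose kernel is a maximal ideal. Then $\theta|_H$ and $\sigma|_H$ have the same kernel, so
$$
\sigma\prec\Ind^K_H(\sigma|_H)\prec\Ind^K_H(\theta|_H)\prec\bigoplus_{\chi\in\widehat{K/H}}\theta\otimes\chi.
$$
The dual action is point-norm continuous. Hence if $\sigma\not\prec\theta\otimes\chi$, then $\sigma\not\prec\bigoplus_{\chi'\in U}\theta\otimes\chi'$ for a neighbourhood $U$ of $\chi$. As $\widehat{K/H}$ is compact and $\ker\sigma$ is prime, this cannot happen for all $\chi$. Thus $\ker\sigma$ contains one of the maximal ideals $\ker(\theta\otimes\chi)$.

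Suppose $K/H$ is finite. Then $\sigma(C^*(K))$ is a finite sum of the algebraically simple $B$-bimodules $B\sigma(g)$. Every ideal $J$ is therefore a finite sum of copies of these bimodules, so $J=\sum_{i=1}^nBx_i$. Put $x:=\sum_ix_i^*x_i$. Since $x^{1/4}\in\sum_iBx_i$, we have $x^{1/2}\le cx$ for some $c>0$. Hence the support projection of $x$ lies in $J$ and is a unit for $J$. It is central, so it equals $0$ or $1$.
\end{proof}

\subsection{Exactness and C$^*$-simplicity}
We refer to~\cite[Chapters~4 and~5]{BO} for the following facts. A countable group $\Gamma$ is exact if and only if for every finite $F\subset\Gamma$ and $\delta>0$ there are nonnegative functions $f_s\in\ell^\infty(\Gamma)$ ($s\in\Gamma$), almost all zero, such that
\begin{equation}\label{eq:exact}
\sum_sf_s=1,\qquad \sum_s|gf_s-f_{gs}|\le\delta\quad(g\in F),
\end{equation}
where $\Gamma$ acts by left translations. In this case the full and reduced crossed products of $Z\otimes\ell^\infty(\Gamma)$ coincide for every unital $\Gamma$-C$^*$-algebra $Z$. Exactness passes to subgroups and extensions. We abbreviate ``unital completely positive'' to ucp.

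A group is \emph{C$^*$-simple} if its reduced C$^*$-algebra is simple; the trivial group is included. By~\cite{KK,BKKO}, such a group acts freely on a compact space in such a way that the orbit closure of every probability measure contains a point mass.

\begin{defn}
A group satisfies \emph{condition} (S) if each of its subgroups $L$ has a virtually solvable normal subgroup with C$^*$-simple quotient. This normal subgroup is then $\Rad L$.
\end{defn}

\subsection{Banach modules and their fibers}
By a \emph{$\Gamma$-module} we mean a complex Banach space $X$ on which $\Gamma$ acts by linear isometries. We write $\|x\|_X$ for the operator norm of $x\in\ell^1(\Gamma)$, and put $\eps(x):=\sum_gx(g)$. Let $\Prob(\Gamma)$ be the set of finitely supported probability measures. If $\Gamma$ is amenable, there is a \emph{Reiter net} $(\nu_i)_i$ in $\Prob(\Gamma)$, that is, a net such that $\|b\nu_i-\eps(b)\nu_i\|_1\to0$ for all $b\in\ell^1(\Gamma)$.

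Let $A$ be an abelian group. For $f\in\ell^1(A)$ and $y\in\widehat A$, put $\hat f(y):=\sum_af(a)y(a)$. For an open set $U\subset\widehat A$, let $\ff(U)$ be the closure in $\ell^1(A)$ of $\{f:\supp\hat f\subset U\}$. We will use regularity of the algebra $\ell^1(A)$ and the following facts, see~\cite[Section~2.6]{Ru}:
\begin{enumerate}
\item[(R1)] for every $y\in U$ there is $f\in\ff(U)$ with $\|f\|_1=\hat f(y)=1$;
\item[(R2)] if $\hat f(y)=0$, there are $k\in\ell^1(A)$ with $\hat k=1$ near $y$ and $\|fk\|_1$ arbitrarily small.
\end{enumerate}

Assume $A$ is normal in $\Gamma$, $X$ is a $\Gamma$-module, and $y\in\widehat A$ has stabilizer $\Gamma_y$. Take the closed linear span of $\Gamma_y$ in $B(X)$ and divide it by the closed ideal generated by $a-y(a)$, $a\in A$. We call the resulting Banach algebra $X_y$ the \emph{fiber} of $X$ at $y$. It is a $\Gamma_y$-module under left multiplication, and we write $\|x\|_y$ for $\|x\|_{X_y}$. Let $p^y_i:=\bar y\nu_i$, where $(\nu_i)_i$ is a Reiter net for $A$. Then $p^y_i$ equals $1$ in $X_y$ and $\|(a-y(a))p^y_i\|_1\to0$. Therefore
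\begin{equation}\label{eq:fiber}
\|x\|_y=\lim_i\|p^y_ix\|_X\qquad(x\in\ell^1(\Gamma_y)).
\end{equation}
For the same reason,
\begin{equation}\label{eq:kill}
\|p^y_iSp^y_i\|\to0\quad\text{if}\ S\in B(X)\ \text{and}\ Sa=a'S\ \text{for some}\ a,a'\in A\ \text{with}\ y(a)\ne y(a').
\end{equation}
This applies to every $g\in\Gamma\setminus\Gamma_y$ and gives
\begin{equation}\label{eq:restrict}
\big\|x|_{\Gamma_y}\big\|_y\le\|x\|_X\qquad(x\in\ell^1(\Gamma)).
\end{equation}

The following is a version of the local principle of Allan~\cite{Al}.

\begin{lemma}\label{lem:near}
Assume $A$ is central in $\Gamma$ and $\|x\|_y<c$. Then there is $k\in\ell^1(A)$ such that $\hat k=1$ near $y$ and $x$ has norm at most $c$ on the submodule $\{\xi\in X:k\xi=\xi\}$.
\end{lemma}

\begin{proof}
Choose $p=p^y_i$ with $\|px\|_X<c$. If $k\xi=\xi$, then $x\xi=px\xi+x(1-p)k\xi$. Now apply (R2) to $1-p$.
\end{proof}

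\section{Primitive ideals induced from amenable subgroups}\label{sec:prim}

Throughout this section $\Gamma$ is a countable exact group and $\rho$ is a tempered representation of $\Gamma$ on a separable Hilbert space $\HH$.

\subsection{Fields of amenable subgroups}
Let $Z\subset B(\HH)$ be an abelian von Neumann algebra normalized by $\rho(\Gamma)$. By reduction theory~\cite[Section~IV.8]{Ta}, we have $Z=L^\infty(Y)$ for a standard nonsingular $\Gamma$-space $Y$ and $\HH=\int^\oplus\HH_y$, and $\rho$ is given by a cocycle of unitaries $\HH_y\to\HH_{gy}$. In particular, we get representations $\rho_y$ of the stabilizers $\Gamma_y$.

By a \emph{system} we mean such an algebra $Z$ together with a measurable family of amenable subgroups $H_y\subset\Gamma_y$ satisfying $H_{gy}=gH_yg^{-1}$. Given a system, let $P_y$ be the kernel of $\rho_y$ in $C^*(H_y)$, let $p_g\in Z$ be the indicator function of $\{y:g\in H_y\}$, and let $\M$ be the von Neumann algebra generated by $Z$ and the operators $p_g\rho(g)$. This algebra is normalized by $\rho(\Gamma)$, and $Z$ lies in its center. For $x\in\C[\Gamma]$, the function
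$$
n_x(y):=\|\rho_y(x|_{H_y})\|
$$
is the smallest element of $Z$ dominating $|\sum_gx(g)p_g\rho(g)|$. Countably many of these functions determine the ideals $P_y$. It follows that these ideals can only grow when $Z$ is replaced by a larger normalized abelian algebra commuting with $\M$.

We call a von Neumann algebra $\mathcal N$ normalized by $\rho(\Gamma)$ \emph{tame} if there is a $\Gamma$-equivariant ucp map $\ell^\infty(\Gamma)\to\mathcal N'$. The algebra $\C1$ is tame, since $\rho$ extends to a ucp map on $\ell^\infty(\Gamma)\rtimes_r\Gamma$ by Arveson's theorem. By compactness of the space of ucp maps, an increasing family of tame algebras generates a tame algebra.

The next lemma is the only place where exactness is used; compare its role in~\cite{Si}.

\begin{lemma}\label{lem:exact}
Consider a system with $Z$ tame. Then $\M$ is tame. Moreover, if $x\in C^*_r(\Gamma)$ lies in $\Ind P_y$ for almost all $y$, then $\rho(x)=0$.
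\end{lemma}

\begin{proof}
Let $\varphi\colon\ell^\infty(\Gamma)\to Z'$ be an equivariant ucp map. The equivariant ucp map $z\otimes f\mapsto z\varphi(f)$ and $\rho$ integrate to a ucp map on the full crossed product of $Z\otimes\ell^\infty(\Gamma)$, which equals the reduced one. By restriction, $\rho$ extends to a representation of $Z\rtimes_r\Gamma$ that is the identity on $Z$. We denote it again by $\rho$.

There is a ucp map $m\colon\ell^\infty(\Gamma)\to Z$ such that $p_hm(hf)=p_hm(f)$ for all $h$ and $f$. Indeed, for finite sets $T\subset F\subset\Gamma$, let $e_T$ be the indicator function of $\{y:H_y\cap F=T\}$. If $e_T\ne0$, then $T$ generates an amenable group, so there is a $T$-invariant state $m_T$ on $\ell^\infty(\Gamma)$. We let $m$ be a cluster point of the maps $\sum_{T\subset F}m_T(\cdot)e_T$ as $F\nearrow\Gamma$.

Let $\Gamma$ act diagonally on $\ell^\infty(\Gamma,Z)$, and consider the invariant C$^*$-subalgebra
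$$
D:=\{w\in\ell^\infty(\Gamma,Z):p_g(gw)=p_gw\ \text{for all}\ g\in\Gamma\}.
$$
It contains $Z$, as $H_y\subset\Gamma_y$. The formula $\iota(f)(s):=s\big(m(s^{-1}f)\big)$ defines an equivariant ucp map $\iota\colon\ell^\infty(\Gamma)\to\ell^\infty(\Gamma,Z)$. It takes values in $D$, by the property of $m$ applied to $h=s^{-1}gs$. Denote by $u_g$ the canonical unitaries in $D\rtimes_r\Gamma$. The elements $p_gu_g$ commute with $D$. Extend $\rho$ to a ucp map $\Phi$ on $D\rtimes_r\Gamma$. Then $\Phi$ is a bimodule map over $Z\rtimes_r\Gamma$, so $\Phi\circ\iota$ is an equivariant ucp map into $\M'$. Thus $\M$ is tame.

Next, let $E(wu_g):=wp_gu_g$. This is the conditional expectation on $D\rtimes_r\Gamma$ given by restriction to a clopen subgroupoid. Take functions $f_s$ as in~\eqref{eq:exact} and put
$$
\mu_s:=\iota(f_s),\qquad w_s:=\mu_s\Big(\sum_tp_{ts^{-1}}\mu_t\Big)^{-1/2}\in D,
$$
with $w_s=0$ where $\mu_s=0$. Define a completely positive map on $D\rtimes_r\Gamma$ by
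$$
\Psi(x):=\sum_{s,t}w_su_sE(u_s^*xu_t)u_t^*w_t.
$$
Then $\Psi(u_g)=c_gu_g$, where $c_g=\sum_{s,t}w_s\,p_{gts^{-1}}\,(gw_t)$. At a point of the spectrum of $D$, the set $H=\{h:p_h=1\}$ is a subgroup, and $\mu(s):=\mu_s$ and $\mu'(gt):=g\mu_t$ are probability measures on $\Gamma$. At this point
$$
c_g=\sum_{C\in H\backslash\Gamma}\sqrt{\mu(C)\mu'(C)}.
$$
Hence $c_e=1$, so $\Psi$ is contractive. Since $\iota$ is positive, \eqref{eq:exact} gives $\|\mu-\mu'\|_1\le\delta$ for $g\in F$, and then $1-\delta\le c_g\le1$. It follows that $\Psi(x)\to x$ for all $x\in C^*_r(\Gamma)$ as $F\nearrow\Gamma$ and $\delta\to0$.

Now let $x$ be as in the statement, and put $z:=E(u_s^*xu_t)\in Z\rtimes_r\Gamma$. The operator $\rho(z)$ is decomposable, with components $\rho_y(E_{H_y}(s^{-1}xt))$, so it is zero by~\eqref{eq:ind}. As $z$ commutes with $D$, we can write $w_su_szu_t^*w_t=u_swzu_t^*$ with $w\in D$, and $\Phi$ vanishes on this element. Hence $\Phi(\Psi(x))=0$, and in the limit $\rho(x)=0$.
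\end{proof}

\begin{prop}\label{prop:system}
Assume $\Gamma$ satisfies \textup{(S)}. Then there is a system such that $Z$ is tame and, for almost all $y$,
\begin{enumerate}
\item[(i)] $P_y$ is a maximal ideal of $C^*(H_y)$;
\item[(ii)] every state on $C^*_r(\Gamma)$ that vanishes on $P_y$ vanishes on $\Gamma\setminus\Gamma_y$;
\item[(iii)] $H_y=\Rad\Gamma_y$.
\end{enumerate}
\end{prop}

\begin{proof}
Call a system good if $Z$ is tame and (i) and (ii) hold. The system with $Z=\C1$ and trivial subgroup is good. We order the systems by inclusion of the algebras $Z$ and domination of the projections $p_g$.

Every increasing sequence of good systems, with algebras $Z_n=L^\infty(Y_n)$, has a good upper bound. Namely, let $Z$ be generated by the $Z_n$, write $y_n$ for the image of $y$ in $Y_n$, and put $H_y:=\bigcup_nH_{y_n}$. Almost everywhere we have $\Gamma_y=\bigcap_n\Gamma_{y_n}\supset H_y$ and $P_{y_n}\subset P_y$. This gives (ii). It also shows that $C^*(H_y)/P_y$ is an inductive limit of simple C$^*$-algebras, which gives (i).

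As $\HH$ is separable, the family $(p_g)_g$ cannot increase strictly along an uncountable ordinal. It therefore suffices to show that if a good system fails (iii), then there is a larger good system with strictly larger subgroups on a set of positive measure.

The group $R_y:=\Rad\Gamma_y/H_y$ is virtually solvable. If its largest solvable normal subgroup is nontrivial, let $K_y/H_y$ be the last nontrivial term of the derived series of that subgroup. Otherwise $R_y$ is finite, and we put $K_y:=\Rad\Gamma_y$. In both cases $K_y/H_y$ is abelian or finite, and it is nontrivial if $R_y$ is. The family $(K_y)_y$ is equivariant. It is also measurable, since membership in each of the subgroups involved is expressed through countably many conditions of the form $g\in\Gamma_y$ and $g\in H_y$.

Let $\M$ be the algebra of the system $(Z,(K_y)_y)$. It is tame by Lemma~\ref{lem:exact}. Its center $L^\infty(\tilde Y)$ contains $Z$. For almost all $t\in\tilde Y$, with image $y\in Y$, the group $K_y$ fixes $t$, and $\rho_t|_{K_y}$ is a factor representation vanishing on $P_y$. By Lemma~\ref{lem:simple} its kernel $Q_t$ is a maximal ideal of $C^*(K_y)$.

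Let $Z_1\subset L^\infty(\tilde Y)$ be generated by $Z$ and the functions $t\mapsto\|\rho_t(x|_{K_y})\|$, $x\in\C[\Gamma]$. This algebra is normalized by $\rho(\Gamma)$ and tame. Its underlying space consists of the pairs $(y,Q)=(y,Q_t)$, and the stabilizer of $(y,Q)$ is $\{g\in\Gamma_y:gQg^{-1}=Q\}$. Consider the system formed by $Z_1$ and the groups $K_y$. Its functions $n_x$ are the same as over $\tilde Y$, so its ideal at $(y,Q)$ is $Q$. Thus (i) holds.

To check (ii), let $\phi$ be a state vanishing on $Q$. As $P_y\subset Q$, it vanishes outside $\Gamma_y$. If $g\in\Gamma_y$ and $gQg^{-1}\ne Q$, then by maximality $1=a+gbg^{-1}$ for some $a,b\in Q$. Hence $\phi(g)=\phi(ag)+\phi(gb)=0$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Induction and reciprocity}
We can now describe the primitive ideals.

\begin{thm}\label{thm:EH}
Let $\Gamma$ be a countable exact group satisfying \textup{(S)}, and let $J\in\Prim C^*_r(\Gamma)$. Then there are a virtually solvable subgroup $H\subset\Gamma$ and a maximal ideal $P\subset C^*(H)$ such that $J=\Ind P$ and, for every ideal $I\subset C^*_r(\Gamma)$,
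\begin{equation}\label{eq:frob}
I\subset\Ind P\quad\text{if and only if}\quad I\cap C^*(H)\subset P.
\end{equation}
\end{thm}

\begin{proof}
Let $\rho$ be an irreducible representation with kernel $J$, and take a system as in Proposition~\ref{prop:system}. We first prove~\eqref{eq:frob} for $(H,P)=(H_y,P_y)$, where $y$ satisfies (i)--(iii). The ``only if'' part follows from~\eqref{eq:ind}. For the converse we use the contraction argument of~\cite{BKKO,BK}.

Assume $I\cap C^*(H)\subset P$. Then there is a state $\phi$ on $C^*_r(\Gamma)$ vanishing on both $I$ and $P$. By (ii) it vanishes outside $L:=\Gamma_y$. By (iii) the group $L/H$ is C$^*$-simple. Let $\Omega$ be a free compact $L/H$-space as in Section~\ref{sec:prelim}, and extend $\phi|_{C^*_r(L)}$ to a state $\tilde\phi$ on $C(\Omega)\rtimes_rL$. Conjugating by a suitable net in $L$, we can make $\phi$ and $\tilde\phi$ converge to states $\psi$ and $\tilde\psi$ such that $\tilde\psi|_{C(\Omega)}$ is a point evaluation. Then $C(\Omega)$ lies in the multiplicative domain of $\tilde\psi$, and freeness implies that $\psi$ vanishes on $L\setminus H$. The ideal $P$ is invariant under $L$, so $\psi$ still vanishes on $I$, on $P$ and on $\Gamma\setminus L$. Hence the GNS-representation of $\psi$ is induced from that of $\psi|_{C^*(H)}$, whose kernel is $P$ by (i). It follows that $I\subset\Ind P$.

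For almost all $y$ we have $\|\rho_y(x)\|\le\|\rho(x)\|$ for all $x\in\C[H_y]$, that is, $J\cap C^*(H_y)\subset P_y$. Therefore $J\subset\Ind P_y$. As $\rho$ is irreducible, the action on $Y$ is ergodic. The functions $y\mapsto\|(\Ind^\Gamma_{H_y}\rho_y|_{H_y})(x)\|$ are measurable and invariant, so $\Ind P_y$ is almost everywhere equal to a single ideal. By Lemma~\ref{lem:exact} this ideal is contained in $J$. Thus $J=\Ind P_y$ for almost all $y$.
\end{proof}

Equivalence~\eqref{eq:frob}, applied to intersections of primitive ideals, describes the Jacobson topology: $J$ lies in the closure of a set $\Sigma\subset\Prim C^*_r(\Gamma)$ if and only if $\bigcap_{I\in\Sigma}I\cap C^*(H)\subset P$.

\section{Summable elements from spectral gaps}\label{sec:gap}

\subsection{Splitting by isotropy}
We will need to annihilate a representation with a spectral gap by a summable function that does not vanish in the trivial representation. For the induction to work we have to consider all Banach modules.

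\begin{defn}
A $\Gamma$-module $X$ has a \emph{gap} if $\|\nu\|_X<1$ for some $\nu\in\Prob(\Gamma)$. The group $\Gamma$ has \emph{property} (P) if every $\Gamma$-module with a gap is annihilated by some $b\in\ell^1(\Gamma)$ with $\eps(b)=1$.
\end{defn}

A group has (P) if all its finitely generated subgroups do. Replacing $\nu$ by $\nu^*\nu$, we may always take $\nu$ symmetric. If $\Gamma$ is amenable, then $\nu^{2n}(e)^{1/2n}\to1$ by Kesten's theorem~\cite{Ke}. Passing to a power, we may then assume that
\begin{equation}\label{eq:kesten}
\nu(e)>0\quad\text{and}\quad\|\nu\|_X\le\nu(e)/2.
\end{equation}

\begin{lemma}\label{lem:nilp}
Virtually nilpotent groups have \textup{(P)}.
\end{lemma}

\begin{proof}
As in~\cite{BLSV}, we use the functional calculus of Dixmier~\cite{Di}. Let $\nu$ be symmetric with $\|\nu\|_X<c<1$. By polynomial growth, $\|e^{it\nu}\|_1=O(|t|^k)$ for some $k$ as $|t|\to\infty$. Hence, for smooth functions $h$ supported in $[c,2]$, Fourier inversion defines elements $h(\nu)\in\ell^1(\Gamma)$ with $\|h(\nu)\|_1\le C\|h\|_{C^{k+2}}$ and $\eps(h(\nu))=h(1)$. Fix such an $h$ with $h(1)=1$, and put $h_n(t):=t^{-n}h(t)$. Then $h(\nu)=\nu^nh_n(\nu)$ and $\|h_n(\nu)\|_1=O(n^{k+2}c^{-n})$. Letting $n\to\infty$, we get $\|h(\nu)\|_X=0$.
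\end{proof}

\begin{lemma}\label{lem:local}
Let $L$ be a group with \textup{(P)} and $\nu\in\Prob(L)$. There is $b\in\ell^1(L)$ with $\eps(b)=1$ and the following property. If $A$ is an abelian group, $X$ is an $(L\times A)$-module, $U\subset\widehat A$ is open and $\|\nu\|_y\le1/2$ for all $y\in U$, then $b\,\ff(U)X=0$.
\end{lemma}

\begin{proof}
Among the $L$-modules on which $\nu$ has norm at most $3/4$, choose one for each possible annihilator, and apply (P) to their $\ell^1$-sum. We get an element $b$ that annihilates all such modules. By Lemma~\ref{lem:near}, the hull of the closed ideal $\{f\in\ell^1(A):bfX=0\}$ does not meet $U$. By regularity this ideal contains $\ff(U)$.
\end{proof}

Consider now an amenable group $G$, an abelian normal subgroup $A$, a finite family $F$ of elements of $G$, and subgroups $M_g$ ($g\in F$) such that $[A,g]\subset M_g\subset A$. For $T\subset F$, let $L_T$ be the group generated by $T$ and put $M_T:=\prod_{g\in T}M_g$. Then $M_T$ is normal in $AL_T$, and $L_T$ commutes with $A$ modulo $M_T$. Define
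$$
T(y):=\{g\in F:y|_{M_g}=1\},\qquad U_T:=\{y\in\widehat A:T(y)\subset T\},\qquad\ff_T:=\ff(U_T).
$$
The sets $U_T$ are open, and $\ff_F=\ell^1(A)$. When $M_g=[A,g]$, the set $T(y)$ records which elements of $F$ fix $y$.

By (R2) for the group $\Z$, we have $(1-a)\ff_T\subset\ff_{T\setminus\{g\}}$ for $g\in T$ and $a\in M_g$. Fix $T$, and let $q_i$ be the product of Reiter nets for the groups $M_g$, $g\in T$. Then $(q_i)_i$ is a Reiter net for $M_T$. Expanding $1-q_i$ as a telescoping sum, we get, for $f\in\ff_T$,
\begin{equation}\label{eq:split}
(1-q_i)f=\sum_{g\in T}f_g,\quad\text{with}\quad f_g\in\ff_{T\setminus\{g\}},\ \ \|f_g\|_1\le2\|f\|_1.
\end{equation}
For a $G$-module $X$, let $X(M_T)$ be the closed linear span of $(1-a)X$, $a\in M_T$. For $\nu\in\Prob(G)$, put
$$
d_T(\nu):=\sup\{\|f\nu\|_X:f\in\ff_T,\ \|f\|_1\le1\}.
$$

The next lemma is our version of the counting argument in the proof of the main theorem of~\cite{CN1}, with~\eqref{eq:split} replacing the orthogonal decomposition used there.

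\begin{lemma}\label{lem:count}
If $b\in\ell^1(L_T)$ and $b\,\ff_TX\subset X(M_T)$, then
$$
d_T(\nu)\le\|\nu-b\nu\|_1+2\sum_{g\in T}d_{T\setminus\{g\}}(\nu).
$$
\end{lemma}

\begin{proof}
For $f\in\ff_T$ and $\xi\in X$, write
$$
f\nu\xi=q_if(\nu-b\nu)\xi+q_ifb\nu\xi+(1-q_i)f\nu\xi.
$$
As $f$ and $b$ commute on $X/X(M_T)$, we have $fb\nu\xi\in X(M_T)$. Hence the second term tends to zero. The third term is estimated by~\eqref{eq:split}.
\end{proof}

Thus, if elements $b$ with $\eps(b)=1$ as in the lemma exist for all subsets of $T$, then $d_T(\nu)\to0$ along a Reiter net for any subgroup containing $L_T$, at a rate that depends only on these elements.

\begin{prop}\label{prop:glue}
Assume all the groups $L_TM_T/M_T$ have \textup{(P)}. Let $X$ be a $G$-module, and suppose there are $\nu_T\in\Prob(L_T)$ such that $\|\nu_{T(y)}\|_y\le1/2$ for all $y\in\widehat A$. Then $X$ is annihilated by some $b\in\ell^1(G)$ with $\eps(b)=1$.
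\end{prop}

\begin{proof}
Let $B$ be the quotient of $\ell^1(G)$ by the annihilator of $X$, with the quotient norm. Let $B_T\subset B$ be the closed linear span of $AL_T$, and let $\bb_T$ be the closed ideal of $B_T$ generated by $1-a$, $a\in M_T$. We will construct, by induction on $|T|$, elements $b_T\in\ell^1(L_T)$ such that
$$
\eps(b_T)=1\quad\text{and}\quad b_T\ff_T\subset\bb_T\ \ \text{in}\ B.
$$
This suffices. Indeed, if the annihilator of $X$ were contained in $\ker\eps$, then $\eps$ would be a character of $B$ vanishing on $\bb_F$, while $b_F\in\bb_F$.

Assume $b_S$ has been constructed for all $S\subsetneq T$. By Lemma~\ref{lem:count}, applied to the $G$-module $B$, and by~\eqref{eq:split}, there is $\nu\in\Prob(L_T)$ such that
\begin{equation}\label{eq:corona}
\|(1-q_i)f\nu\|_B\le\|f\|_1/2\quad\text{for all}\ f\in\ff_T\ \text{and all}\ i.
\end{equation}
We now imitate the construction of the Busby invariant of an extension. Consider the submultiplicative seminorm
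$$
|x|:=\sup\{\|ux\|:u\in\bb_T,\ \|u\|\le1\}
$$
on $B_T$. The elements $1-q_i$ form a two-sided approximate unit of norm at most $2$ in $\bb_T$. Hence $|x|\le\|x\|\le2|x|$ for $x\in\bb_T$, so $\bb_T$ embeds as a closed ideal into the Hausdorff completion of $(B_T,|\cdot|)$. Let $Q$ be the quotient of this completion by $\bb_T$. It is a module over $(L_TM_T/M_T)\times A$.

By~\eqref{eq:corona} we have $|f\nu|\le\|f\|_1/2$ for $f\in\ff_T$. Taking $f$ as in (R1), we see that $\nu$ has norm at most $1/2$ in the fibers of $Q$ over $U_T$. By Lemma~\ref{lem:local} there is $b'\in\ell^1(L_T)$ with $\eps(b')=1$ and $b'\ff_TQ=0$.

Consider also the space $X^{M_T}$ of $M_T$-invariant vectors. Its fiber at $y\in U_T$ is zero if $T(y)\ne T$. If $T(y)=T$, then $\nu_T$ has norm at most $1/2$ in this fiber, by~\eqref{eq:fiber}. Hence there is $b''\in\ell^1(L_T)$ with $\eps(b'')=1$ and $b''\ff_TX^{M_T}=0$.

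Take $f$ with $\supp\hat f\subset U_T$, and choose $f'\in\ff_T$ with $f'f=f$. As $b'f$ vanishes in $Q$, there is $u\in\bb_T$ with $|b'f-u|=0$. Then $(1-a)(b'f-u)=0$ for all $a\in M_T$, so $b'f-u$ maps $X$ into $X^{M_T}$. Since $B$ acts faithfully on $X$, we get $b''f'(b'f-u)=0$ in $B$. The elements $f'$ and $b'$ commute modulo $\bb_T$, so $b''b'f\in\bb_T$. Therefore we can take $b_T:=b''b'$.
\end{proof}

\begin{cor}\label{cor:abelian}
Let $A$ be an abelian normal subgroup of an amenable group $\Gamma$. If $L[A,L]/[A,L]$ has \textup{(P)} for every subgroup $L\subset\Gamma$, then $\Gamma$ has \textup{(P)}.
\end{cor}

\begin{proof}
Given a module with a gap, take $\nu$ as in~\eqref{eq:kesten}. Put $F:=\supp\nu$ and $M_g:=[A,g]$, so that $M_T=[A,L_T]$ and $T(y)=F\cap\Gamma_y$. By~\eqref{eq:restrict}, the proposition applies with $\nu_T:=\nu|_T/\nu(T)$ for $T\ne\emptyset$.
\end{proof}

\subsection{Groups of Heisenberg type}
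Corollary~\ref{cor:abelian} gives nothing when $A$ is central, so we also have to treat normal subgroups with central commutators. We start with an elementary case of polynomial recurrence.

\begin{lemma}\label{lem:recurrence}
Let $\beta\colon V\times V\to\T$ be a bicharacter on an abelian group $V$ such that $W:=\{u:\beta(u,\cdot)=1\}$ has infinite index. Let $\Lambda\subset\widehat V$ be finite, $\delta>0$, and put
$$
E:=\{u\in V:|\lambda(u)-1|<\delta\ \text{for all}\ \lambda\in\Lambda\}.
$$
Then there are $u,v\in E$ such that $|\beta(u,u)-1|<\delta$ and $|\beta(u,v)-1|\ge1$.
\end{lemma}

\begin{proof}
Let $m$ be an invariant mean on $V$. Finitely many translates of $E$ cover $V$, so $m(E)>0$. A character $\psi$ with $|\psi-1|<1$ on $E$ satisfies $|m(\psi1_E)|\ge m(E)/2$. By Bessel's inequality there are only finitely many such characters. Hence the set $N$ of all $u$ such that $|\beta(u,\cdot)-1|<1$ on $E$ is a finite union of cosets of $W$.

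We can thus choose inductively $u_1,u_2,\ldots\in V$ so that no nontrivial combination of them with coefficients $0,\pm1$ lies in $N$. By compactness, Ramsey's theorem and a diagonal argument, we may assume that $\lambda(u_i)$ ($\lambda\in\Lambda$), $\beta(u_i,u_i)$, $\beta(u_i,u_j)$ and $\beta(u_j,u_i)$ all have limits as $j>i\to\infty$. Put $w_i:=u_{2i}-u_{2i+1}$. Then $\lambda(w_i)\to1$, $\beta(w_i,w_j)\to1$ for $i\ne j$, and $\beta(w_i,w_i)$ converges to some $c\in\T$. Choose $l\ge1$ with $|c^l-1|<\delta$. For large $i$, the element $u:=w_{i+1}+\dots+w_{i+l}$ lies in $E\setminus N$ and satisfies $|\beta(u,u)-1|<\delta$.
\end{proof}

We say that a group $H$ of invertible isometries of a nonzero Banach space is of \emph{Heisenberg type} if $[H,H]\subset Z(H)=\T1$. Put $V:=H/\T$. The \emph{rank} of an invertible isometry $g$ normalizing $H$ is the index of the subgroup $V^g$ of fixed points, or equivalently, the order of $(g-1)V$.

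These notions are compatible with ultraproducts. Indeed, for every nonscalar $u\in H$ there is $v\in H$ with $|[u,v]-1|\ge1$. Hence an ultraproduct of groups of Heisenberg type acts on the ultraproduct of the Banach spaces as a group of Heisenberg type, whose quotient by $\T$ is the ultraproduct of the groups $V$. The rank of an ultraproduct of isometries is therefore finite exactly when their ranks have a finite limit.

\begin{lemma}\label{lem:radius}
Let $H$ be of Heisenberg type, and let $x=\sum_gc_gg$ be a finite linear combination of invertible isometries normalizing $H$. Let $x_0$ be the sum of the terms with $g$ of finite rank. Then the spectral radius of $x_0$ is at most $\|x\|$.
\end{lemma}

\begin{proof}
Let $S$ be a finite set of isometries of finite rank, and let $g$ have infinite rank. We claim that, after passing to an ultrapower, there are $u,v\in H$ such that $u$, $v$ and $z:=u^{-1}gug^{-1}$ commute with $S$, while $[u,z]=1$ and $[v,z]\ne1$.

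Let $V_0\subset V$ be the finite index subgroup fixed by $S':=S\cup g^{-1}Sg$. Each $s\in S'$ defines a character $u\mapsto[u,s]$ of $V_0$. Consider the bicharacter $\beta(u,v):=[v,u^{-1}gug^{-1}]$ on $V_0$. The commutator pairing on $V$ is nondegenerate, so the annihilator of $V_0$ in $V$ is finite. Since $(g-1)V_0$ is infinite, $\beta$ satisfies the assumption of Lemma~\ref{lem:recurrence}. Applying that lemma with $\delta=1/n$, we get sequences that represent the required elements $u$ and $v$ in the ultrapower.

Let $g_1,\dots,g_m$ be the isometries of infinite rank occurring in $x$. Apply the claim successively to $g_j$, with $S$ consisting of the isometries occurring in $x_0$ and the previously constructed elements $u_i,z_i$ ($i<j$), which have rank one. The elements $u_j,z_j$ generate an abelian group $A$ commuting with the isometries in $x_0$.

Take $y\in\widehat A$. Conjugation by $v_j$ fixes $x_0$, so by~\eqref{eq:fiber} the norm $\|x_0\|_y$ does not change when $y$ is multiplied by the character $[v_j,\cdot]$. This changes $y(z_j)$ but not $y(z_i)$ for $i<j$. To estimate $\|x_0\|_y$ we may therefore assume that $y(z_j)\ne1$ for all $j$. As $g_ju_j=u_jz_jg_j$, we then have $p^y_ig_jp^y_i\to0$ by~\eqref{eq:kill}. Hence $\|x_0\|_y\le\|x\|$.

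Let $c>\|x\|$. By Lemma~\ref{lem:near} and regularity of $\ell^1(A)$, we can write $1=f_1+\dots+f_l$ so that $x_0$ has norm at most $c$ on the range of each $f_k\in\ell^1(A)$. These ranges are $x_0$-invariant, so $\|x_0^n\|\le c^n\sum_k\|f_k\|_1$ for all $n$.
\end{proof}

Now let $N$ be a normal subgroup of $\Gamma$ such that $C:=[N,N]$ is central in $\Gamma$. For a subgroup $M\subset C$, put $V(M):=(N/M)/Z(N/M)$.

\begin{prop}\label{prop:heis}
Assume $\Gamma$ is amenable, and $LM/M$ has \textup{(P)} for all subgroups $M\subset C$ and $L\subset\Gamma$ such that $L$ acts on $V(M)$ through a finite group. Then $\Gamma$ has \textup{(P)}.
\end{prop}

\begin{proof}
Let $X$ be a module with a gap, take $\nu$ as in~\eqref{eq:kesten} and put $F:=\supp\nu$. For $e\in S\subset F$, put $\mu_S:=\nu|_S/\nu(S)$.

For $\omega\in\widehat C$, let $V_\omega:=V(\ker\omega)$, $A_\omega:=Z(N/\ker\omega)$ and $\rk_\omega g:=[V_\omega:V_\omega^g]$. The fiber $X_\omega$ is a module over $\Gamma/\ker\omega$, so for $\chi\in\widehat{A_\omega}$ we can form its fiber $X_{\omega,\chi}$, which is a module over $\Gamma_\chi\supset N$. If it is nonzero, then $N$ and $\T$ generate a group of Heisenberg type on it, with quotient $V_\omega$. By~\eqref{eq:restrict},
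\begin{equation}\label{eq:double}
\big\|\nu|_{\Gamma_\chi}\big\|_{\omega,\chi}\le\nu(e)/2.
\end{equation}

We claim that there is $r\ge1$ such that for all $\omega$ and $\chi$ we have
\begin{equation}\label{eq:r}
\|\mu_S^r\|_{\omega,\chi}\le1/4\quad\text{for some}\ S\ \text{with}\ e\in S\subset\{g\in F\cap\Gamma_\chi:\rk_\omega g\le r\}.
\end{equation}
Otherwise choose a counterexample $(\omega_r,\chi_r)$ for every $r$, and take the ultraproduct of the spaces $X_{\omega_r,\chi_r}$ along a free ultrafilter. We may assume that $F\cap\Gamma_{\chi_r}$ does not depend on $r$. Let $S$ be the set of its elements whose ranks have a finite limit. By~\eqref{eq:double} and Lemma~\ref{lem:radius}, the spectral radius of $\mu_S$ on the ultraproduct is at most $1/2$. Hence some fixed power of $\mu_S$ has norm less than $1/4$ for almost all $r$ with respect to the ultrafilter. For large $r$ this contradicts the choice of $(\omega_r,\chi_r)$.

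Fix such an $r$. For $g\in F$, $T\subset F$ and $\omega\in\widehat C$, put
$$
C_g:=\bigcap_{\omega':\,\rk_{\omega'}g\le r}\ker\omega',\qquad C_T:=\prod_{g\in T}C_g,\qquad T(\omega):=\{g\in F:\omega|_{C_g}=1\}.
$$
We will apply Proposition~\ref{prop:glue} to $A=C$ and $M_g=C_g$.

Let us check that $L_T$ acts on $V(C_T)$ through a finite group. Let $L$ be generated by $k$ conjugates of $g\in T$. If $\rk_\omega g\le r$, then $L$ fixes pointwise a subgroup $V_0\subset V_\omega$ of index at most $r^k$, and $(h-1)V_\omega\subset W$ for all $h\in L$ and one subgroup $W$ of order at most $r^k$. Thus $L$ acts on $V_\omega$ through a group of order at most $|\operatorname{Hom}(V_\omega/V_0,W)|$, which is bounded independently of $\omega$. The group $V(C_g)$ embeds into the product of these $V_\omega$, and $L$ has finitely many subgroups of any given index. Hence $L$ acts through a finite group on $V(C_g)$, and then on its quotient $V(C_T)$. So the normal closure of each $g\in T$ has locally finite image in $\operatorname{Aut}V(C_T)$. A product of locally finite normal subgroups is locally finite, so the image of $L_T$ is finite. Consequently $L_TC_T/C_T$ has (P).

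It remains to estimate the norms in the fibers $X_\omega$. For every $T\subset F$, choose $\nu'_T\in\Prob(L_T)$ with $\|\nu'_T-\mu_S^r\nu'_T\|_1\le1/4$ whenever $e\in S\subset T$. Every $g\in F$ with $\rk_\omega g\le r$ lies in $T(\omega)$, so~\eqref{eq:r} gives
\begin{equation}\label{eq:half}
\|\nu'_T\|_{\omega,\chi}\le1/2\quad\text{for}\ T=T(\omega)\cap\Gamma_\chi.
\end{equation}
Let $b_T\in\ell^1(L_T)$ be a lift of the element given by Lemma~\ref{lem:local} for $L_TC_T/C_T$ and $\nu'_T$.

Fix $\omega$, and consider the setting of Lemma~\ref{lem:count} for $G=\Gamma/\ker\omega$, $A=A_\omega$, the family $T(\omega)$ and $M_g=[A_\omega,g]$. For $T\subset T(\omega)$, the quotient $X_\omega/X_\omega(M_T)$ is a module over $(L_TC_T/C_T)\times A_\omega$. At $\chi\in U_T$, either its fiber is zero or~\eqref{eq:half} applies. Hence $b_T\ff_TX_\omega\subset X_\omega(M_T)$. The elements $b_T$ do not depend on $\omega$, so Lemma~\ref{lem:count} gives $\nu_{T(\omega)}\in\Prob(L_{T(\omega)})$, depending only on the set $T(\omega)$, such that $\|\nu_{T(\omega)}\|_\omega\le1/2$. Thus Proposition~\ref{prop:glue} applies.
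\end{proof}

\subsection{Virtually solvable groups}
Together the two reductions give the following result.

\begin{thm}\label{thm:P}
Every virtually solvable group has \textup{(P)}.
\end{thm}

\begin{proof}
We prove by induction on $d$ that $\Gamma$ has (P) if it has a nilpotent normal subgroup $N$ such that $\Gamma/N$ is virtually solvable of derived length at most $d$. For $d=0$ this is Lemma~\ref{lem:nilp}. Let $d\ge1$. We will use Corollary~\ref{cor:abelian} and Proposition~\ref{prop:heis} to replace $\Gamma$ by groups $\bar L=LM/M$ with $M\subset N$. These satisfy the same assumption with respect to $\bar N:=(LM\cap N)/M$. Consider four cases.

(1) There is a finite index subgroup $\Gamma_0$ such that $N\cap\Gamma_0$ lies in the second center of $\Gamma_0$. We may assume that $\Gamma_0$ is normal and $\Gamma_0^{(d)}\subset N$. Then $\Gamma_0^{(d-1)}$ is a nilpotent normal subgroup of $\Gamma$, and the inductive assumption applies.

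(2) The group $\Gamma$ acts on $N/Z(N)$ through a finite group. Apply Corollary~\ref{cor:abelian} to $A=Z(N)$. The commutators of $\bar N$ with a finite index subgroup of $\bar L$ lie in $(LM\cap A)/M$, which is central in $\bar L$. So $\bar L$ falls under (1).

(3) The group $[N,N]$ is central in $\Gamma$. Apply Proposition~\ref{prop:heis}. The groups $\bar L$ occurring there fall under (2).

(4) In general, we use induction on the nilpotency class $c$ of $N$. If $c\le2$, then Corollary~\ref{cor:abelian} for $A=[N,N]$ reduces the problem to (3). If $c\ge3$, the term $A=\gamma_{c-1}(N)$ of the lower central series is abelian. In the corresponding groups $\bar L$ the subgroup $\gamma_{c-1}(\bar N)$ is central, so $\bar N$ has class at most $c-1$.
\end{proof}

\section{Ideal separation}\label{sec:ISP}

\subsection{Main results}
We now combine Theorems~\ref{thm:EH} and~\ref{thm:P}.

\begin{thm}\label{thm:main}
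Assume every finitely generated subgroup of $\Gamma$ is exact and satisfies \textup{(S)}. Then $\Gamma$ has the ideal separation property. More generally, for every action of $\Gamma$ on a locally compact Hausdorff space $X$, every ideal of $C_0(X)\rtimes_r\Gamma$ is the closure of its intersection with $\ell^1(\Gamma,C_0(X))$.
\end{thm}

\begin{proof}
Let $I$ be an ideal of $C^*_r(\Gamma)$. It is the closure of the union of its intersections with the C$^*$-algebras of finitely generated subgroups, so we may assume that $\Gamma$ is finitely generated. The closure of $I\cap\ell^1(\Gamma)$ is an ideal. It therefore suffices to show that if a primitive ideal $J$ does not contain $I$, then it does not contain $I\cap\ell^1(\Gamma)$.

Write $J=\Ind P$, with $P\subset C^*(H)$ as in Theorem~\ref{thm:EH}. Choose a representation $\pi$ of $C^*_r(\Gamma)$ with kernel $I$ and a representation $\sigma$ of $H$ with kernel $P$. By~\eqref{eq:frob} and maximality of $P$, there is $x\in C^*(H)$ with $\pi(x)=0$ and $\sigma(x)=1$.

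The representation $\pi|_H\otimes\bar\sigma$ has no almost invariant vectors. Otherwise there would be Hilbert--Schmidt operators $K_i$ with $\|K_i\|_2=1$ and $\|\pi(h)K_i-K_i\sigma(h)\|_2\to0$ for all $h\in H$. The same would then hold with $x$ in place of $h$, which is absurd. By uniform convexity of Hilbert spaces, $\pi|_H\otimes\bar\sigma$ has a gap. By Theorem~\ref{thm:P} it is annihilated by some $b\in\ell^1(H)$ with $\eps(b)=1$.

Since $H$ is amenable, $\sigma\otimes\bar\sigma$ weakly contains the trivial representation~\cite{Be}. Hence $(\sigma\otimes\bar\sigma)(b)\ne0$. It follows that there is a matrix coefficient $c$ of $\bar\sigma$ such that the pointwise product $cb\in\ell^1(H)$ satisfies $\sigma(cb)\ne0$. On the other hand, $\pi(cb)$ is a slice of $(\pi|_H\otimes\bar\sigma)(b)=0$. Thus $cb\in I\cap\ell^1(\Gamma)$, and $cb\notin J$ because $J\cap C^*(H)\subset P$.

For the second statement, let $X^+$ be the one-point compactification of $X$, and consider $U:=C(X^+,\T)$ as a discrete abelian group. Exactness and (S) are preserved under extensions with abelian kernel, so the first statement applies to $U\rtimes\Gamma$. We have a surjection
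$$
C^*_r(U\rtimes\Gamma)=C^*(U)\rtimes_r\Gamma\to C(X^+)\rtimes_r\Gamma
$$
that maps $\ell^1(U\rtimes\Gamma)$ into $\ell^1(\Gamma,C(X^+))$. An ideal $I$ of $C_0(X)\rtimes_r\Gamma$ is also an ideal of $C(X^+)\rtimes_r\Gamma$. Applying the first statement to its pre-image, we see that $I\cap\ell^1(\Gamma,C(X^+))$ is dense in $I$. Finally, the Fourier coefficients of elements of $I$ lie in $C_0(X)$.
\end{proof}

\begin{cor}\label{cor:linear}
The conclusions of Theorem~\ref{thm:main} hold for every subgroup of $\operatorname{GL}_n(k)$, where $k$ is an arbitrary field. The conclusion of Theorem~\ref{thm:EH} holds for every finitely generated such subgroup.
\end{cor}

\begin{proof}
Countable linear groups are exact~\cite{GHW}. It remains to check that $\operatorname{GL}_n(k)$ satisfies (S) when the field $k$ is finitely generated.

We first recall why every amenable subgroup $R$ is virtually solvable. Let $\mathbf G$ be the quotient of the Zariski closure of $R$ by its connected solvable radical. The image $\bar R$ of $R$ is dense in $\mathbf G$ and is linear over a finite extension $k'$ of $k$. By Tits' theorem~\cite{Ti}, a linear group without nonabelian free subgroups has a solvable normal subgroup with locally finite quotient. For $\bar R$ this subgroup is finite, as $\mathbf G^\circ$ is semisimple. Hence $\bar R$ is a torsion group. Only finitely many roots of unity have a given degree over $k'$, so $\bar R$ has finite exponent, and then so does $\mathbf G$. Thus $\mathbf G$ contains no nontrivial tori and must be finite.

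Now let $L\subset\operatorname{GL}_n(k)$. The Zariski closure of $\Rad L$ is virtually solvable and normalized by $L$, so its intersection with $L$ is $\Rad L$. It follows that $L/\Rad L$ is a linear group with trivial amenable radical. Such groups are C$^*$-simple by~\cite{BKKO}.
\end{proof}

In particular, all actions of linear groups have the ideal intersection property, which answers the question raised in~\cite{AR}.

\begin{remark}
By~\cite{BKKO}, a group with trivial amenable radical and only countably many amenable subgroups is C$^*$-simple. Hence (S) also holds for every countable group whose amenable subgroups are virtually polycyclic, and Theorems~\ref{thm:EH} and~\ref{thm:main} apply to all such groups that are exact. This includes all hyperbolic groups, whether linear or not.
\end{remark}

\subsection{Nonexact groups}
Let $G$ be a finitely generated group. An operator in the uniform Roe algebra $\ell^\infty(G)\rtimes_rG\subset B(\ell^2(G))$ is called a \emph{ghost} if its matrix entries tend to zero at infinity. The ghosts form an ideal containing the algebra $\mathcal K$ of compact operators. By a theorem of Roe and Willett~\cite{RW}, there is a noncompact ghost unless $G$ has property~A, that is, unless $G$ is exact. Finitely generated nonexact groups were constructed by Gromov~\cite{Gr}; see also~\cite{Os}. The next result therefore answers~\cite[Question~E]{AT}.

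\begin{thm}\label{thm:nonexact}
If $G$ is finitely generated and not exact, then $\Gamma:=\Z\wr G$ does not have the ideal separation property.
\end{thm}

\begin{proof}
Let $S$ be a noncompact ghost. It lies in the C$^*$-algebra generated by the translations $\lambda_g$ and a sequence of projections $e_n\in\ell^\infty(G)$. These projections belong to the C$^*$-algebra generated by the unitary $u:=\exp(i\sum_{n\ge1}3^{-n}e_n)$. Define a representation $\pi$ of $\Gamma$ on $\ell^2(G)$ by sending $g\in G$ to $\lambda_g$ and the generator of $\Z$ to $u$. It is induced from a character of the abelian group $A:=\bigoplus_G\Z$, so it is tempered, and $S\in\pi(C^*_r(\Gamma))$. Hence the ideal $I:=\pi^{-1}(\mathcal K)$ is strictly smaller than the pre-image $J$ of the ideal of ghosts.

If $b\in J\cap\ell^1(\Gamma)$, then $\pi(b)=\sum_gf_g\lambda_g$ with $\sum_g\|f_g\|_\infty<\infty$, and all $f_g$ lie in $c_0(G)$. So $\pi(b)$ is compact. Thus $J\cap\ell^1(\Gamma)\subset I$, and this intersection is not dense in $J$.
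\end{proof}

\begin{remark}
Austad and Thiel~\cite{AT} also ask whether a pair of reduced C$^*$-algebras of discrete groups can fail Tomiyama's property (F), which says that product states separate the ideals of the minimal tensor product. The pair $(C^*_r(\Gamma),C^*_r(G))$ above does. Indeed, take $x$ with $\pi(x)=S$, and let $\Delta\colon C^*_r(\Gamma)\to C^*_r(\Gamma)\otimes C^*_r(G)$ be the diagonal map defined by $\Gamma\to G$. By~\eqref{eq:ind} we have $x\in\Ind(I\cap C^*(A))$, so $\Delta(x)$ lies in the kernel of the quotient map onto $(C^*_r(\Gamma)/I)\otimes C^*_r(G)$. On the other hand, $(\pi\otimes\operatorname{id})\Delta(x)$ is conjugate to $S\otimes1$ by a unitary commuting with $c_0(G)\otimes1$, so $\Delta(x)\notin I\otimes C^*_r(G)$. The kernel and $I\otimes C^*_r(G)$ are therefore different ideals annihilated by the same product states.
\end{remark}

\begin{thebibliography}{BKKO}

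\bibitem[Al]{Al} G.~R. Allan, \emph{Ideals of vector-valued functions}, Proc. London Math. Soc. (3) \textbf{18} (1968), 193--216.

\bibitem[AR]{AR} A.~Austad and S.~Raum, \emph{Detecting ideals in reduced crossed product C$^*$-algebras of topological dynamical systems}, arXiv:2301.01027.

\bibitem[AT]{AT} A.~Austad and H.~Thiel, \emph{The ideal separation property for reduced group C$^*$-algebras}, arXiv:2408.14880.

\bibitem[Be]{Be} M.~E.~B. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. \textbf{100} (1990), 383--401.

\bibitem[Bo1]{Bo1} J.~Boidol, \emph{$*$-regularity of exponential Lie groups}, Invent. Math. \textbf{56} (1980), 231--238.

\bibitem[Bo2]{Bo2} J.~Boidol, \emph{$*$-regularity of some classes of solvable groups}, Math. Ann. \textbf{261} (1982), 477--481.

\bibitem[BLSV]{BLSV} J.~Boidol, H.~Leptin, J.~Sch\"urman, and D.~Vahle, \emph{R\"aume primitiver Ideale von Gruppenalgebren}, Math. Ann. \textbf{236} (1978), 1--13.

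\bibitem[BKKO]{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy, and N.~Ozawa, \emph{C$^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES \textbf{126} (2017), 35--71.

\bibitem[BO]{BO} N.~P. Brown and N.~Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Graduate Studies in Mathematics, vol.~88, American Mathematical Society, 2008.

\bibitem[BK]{BK} R.~S. Bryder and M.~Kennedy, \emph{Reduced twisted crossed products over C$^*$-simple groups}, Int. Math. Res. Not. (2018), no.~6, 1638--1655.

\bibitem[CN1]{CN1} J.~Christensen and S.~Neshveyev, \emph{The primitive spectrum of C$^*$-algebras of \'etale groupoids with abelian isotropy}, preprint (2024).

\bibitem[CN2]{CN2} J.~Christensen and S.~Neshveyev, \emph{The ideal structure of C$^*$-algebras of \'etale groupoids with isotropy groups of local polynomial growth}, arXiv:2412.11805.

\bibitem[Di]{Di} J.~Dixmier, \emph{Op\'erateurs de rang fini dans les repr\'esentations unitaires}, Publ. Math. IH\'ES \textbf{6} (1960), 13--25.

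\bibitem[Ec]{Ec} S.~Echterhoff, \emph{On maximal prime ideals in certain group C$^*$-algebras and crossed product algebras}, J. Operator Theory \textbf{23} (1990), 317--338.

\bibitem[GR]{GR} E.~C. Gootman and J.~Rosenberg, \emph{The structure of crossed product C$^*$-algebras: a proof of the generalized Effros--Hahn conjecture}, Invent. Math. \textbf{52} (1979), 283--298.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem[GHW]{GHW} E.~Guentner, N.~Higson, and S.~Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES \textbf{101} (2005), 243--268.

\bibitem[Hu]{Hu} J.~B. Hume, \emph{Quasi-regular representations, algebraic covers, and singular ideals}, arXiv:2612.01690.

\bibitem[KK]{KK} M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced C$^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

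\bibitem[Ke]{Ke} H.~Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. \textbf{7} (1959), 146--156.

\bibitem[Os]{Os} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem[RW]{RW} J.~Roe and R.~Willett, \emph{Ghostbusting and property A}, J. Funct. Anal. \textbf{266} (2014), 1674--1684.

\bibitem[Ru]{Ru} W.~Rudin, \emph{Fourier analysis on groups}, Interscience, 1962.

\bibitem[Sa]{Sa} J.-L. Sauvageot, \emph{Id\'eaux primitifs induits dans les produits crois\'es}, J. Funct. Anal. \textbf{32} (1979), 381--392.

\bibitem[Si]{Si} A.~Sierakowski, \emph{The ideal structure of reduced crossed products}, M\"unster J. Math. \textbf{3} (2010), 237--261.

\bibitem[Ta]{Ta} M.~Takesaki, \emph{Theory of operator algebras I}, Springer, 1979.

\bibitem[Ti]{Ti} J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

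\end{thebibliography}

\end{document}
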